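# Contractibility of stability spaces and cluster complexes of acyclic quivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Q$ be any finite acyclic quiver. We prove that the space of stability conditions on $D^b(kQ)$ is contractible. For every $N\ge3$ we prove the same for the principal component of the stability space of the $N$-Calabi–Yau category of $Q$, on which the Artin group of $Q$ acts freely. We also show that the cluster complex of every non-Dynkin $Q$ is contractible, and that the cluster braid group and the dual Artin group of $Q$ are both the Artin group.

## 1. Introduction

Let $k$ be algebraically closed, and let $Q$ be a finite acyclic quiver with vertex set $I$ of size $n$. The Artin group $A=\mathrm{Br}(Q)$ has generators $t_i$, $i\in I$. Two generators commute if their vertices are not joined, and satisfy the braid relation if they are joined by exactly one arrow.

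Let $D_N$ be the finite-dimensional derived category of the Ginzburg dg algebra $\Gamma_NQ$, and put $D_\infty=D^b(kQ)$. All stability conditions satisfy the support property with respect to $K_0$. We write $\mathrm{Stab}^\circ$ for the component containing those with heart $\operatorname{mod}kQ$.

Qiu and Tang [QT] introduced $\mathrm X$-evolution flows to compute homotopy types of cluster complexes. This is part of a programme relating exchange graphs, braid groups and stability spaces. Their applications cover Dynkin and Euclidean quivers. We treat all acyclic quivers, including the stability spaces.

**Theorem A.**
1. $\mathrm{Stab}(D^b(kQ))$ is contractible.
2. For $3\le N<\infty$, $\mathrm{Stab}^\circ(D_N)$ is contractible. The group $A$ acts on it freely and properly discontinuously by spherical twists, so the quotient is a $K(A,1)$.

**Theorem B.** The cluster complex of $Q$ is contractible unless all components of $Q$ are Dynkin. For every $Q$, the fundamental group of the cluster exchange graph is generated by squares and pentagons, and the fundamental group of the cluster exchange groupoid is $\mathrm{Br}(Q)$.

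The last assertion is conjectured in [QT] for Dynkin and Euclidean quivers.

**Theorem C.** Let $W$ be a finitely generated Coxeter group with labels in $\{2,3,\infty\}$, and $c$ a Coxeter element. The interval complex of $[1,c]$ is a classifying space for the Artin group of $W$. In particular, the dual and standard Artin groups are isomorphic.

### Previous results

Theorem A was known for Dynkin quivers [QW]. Part 1 was also known for generalized Kronecker quivers and type $\widetilde A$ [DK, HKK], and part 2 in type $\widetilde A$ [Q, Wa]. Connectedness of $\mathrm{Stab}(D^b(kQ))$ is stated in [OW], which we do not use. I know of no earlier proof in type $\widetilde E$ or for general wild quivers. For arbitrary triangulated categories, components of stability spaces need not be contractible [CHQY].

The first two assertions of Theorem B were known in the Dynkin and Euclidean cases [QT]; see also [YZ]. The sequel [QT2] proves acyclicity of $\mathrm X$-foliations.

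Theorem C was known for finite groups [Be, BW], affine groups [MS, PS] and rank three [DPS]. The group isomorphism alone was also known for extra-large type [XL].

### Method and credit

We prove that $\mathrm{Stab}^\circ(D_N)$ is homotopy equivalent to the universal cover of the interval complex (§§5–6), and that this cover is contractible (§4). The latter uses the $K(\pi,1)$ property of $A$ and faithfulness of the twist action.

A proof of the $K(\pi,1)$ conjecture was announced in [OAI]. I recall from it the idea of measuring spherical cosets by harmonic extensions of the cohomological layers of a framed spherical object. I did not have its text, so §3 proves what is needed in full. I claim no novelty for Theorem 3.1.

Lemma 5.1 is close in spirit to [Li], and Lemma 5.2 is a form of the analysis in [SvR]. The quotient complex in §4 goes back to Bestvina [Bs], and the open sets in §7 to Asai [As].

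## 2. Conventions and standard facts

Put $\mathcal A=\operatorname{mod}kQ$ and $\Lambda=K_0(\mathcal A)\otimes\mathbb R$. The simples $S_i$ have classes $\alpha_i$. The Euler form is $\langle\, ,\rangle$ and its symmetrization is $(\, ,)$. We write $D^{\le j}$ for the standard aisles. A *length heart* is a heart of a bounded t-structure in which every object has finite length.

**Exceptional subcategories.** Let $NC$ be the poset of wide subcategories of $\mathcal A$ generated by exceptional sequences. Its extreme elements are $0$ and $c=\mathcal A$. We use the following facts [CB, IS, HK].

* A rigid module generates an element of $NC$. Each $w\in NC$ is the module category of an acyclic quiver, and its left and right Hom–Ext perpendiculars ${}^\perp w$ and $w^\perp$ lie in $NC$.
* Mutations act transitively on the full exceptional sequences of $w$.
* Taking the product of the reflections in such a sequence gives a poset isomorphism from $NC$ to the interval $[1,c]$ in the absolute order of the Weyl group. It sends rank to reflection length.

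Write $w=\langle u,v\rangle$ if $u,v$ generate $w$ and $\operatorname{Hom}^*(v,u)=0$. Let $P_w$, $J_w$ and $\nu_w$ be the basic projective generator, injective cogenerator and Serre functor of $w$. There are functorial triangles
$$p_wY\to Y\to L_wY,\qquad p_wY\in D^b(w),\quad L_wY\in D^b(w^\perp).$$
If $w=\langle v,E\rangle$ with $E$ exceptional, then $\nu_wE=L_vE$.

The right adjoint $p_w$ sends injectives to injectives of $w$, and the left adjoint sends projectives to projectives of $w$. Thus for a module $M$, the object $p_wM$ is a complex of injectives of $w$ in degrees $0,1$, and
$$L_wM=M'\oplus B_{w,M}[1],\tag{2.1}$$
where $M',B_{w,M}\in w^\perp$ and $B_{w,M}$ embeds in an object of $w$.

**Calabi–Yau categories.** For $3\le N<\infty$ there is a functor $\iota:D_\infty\to D_N$ identifying the standard hearts, with
$$\operatorname{Hom}(\iota X,\iota Y)=\operatorname{Hom}(X,Y)\oplus\operatorname{Hom}(Y,X[N])^*\tag{2.2}$$
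[Ke]. We usually omit $\iota$. An exceptional object $E$ becomes spherical, with twist $t_E$, and $t_i\mapsto t_{S_i}$ defines an action of $A$ up to isomorphism [ST].

**Lemma 2.1.** For a full exceptional sequence $(E_1,\dots,E_r)$ of $w$, the functor $t_w=t_{E_1}\cdots t_{E_r}$ depends only on $w$. We have $t_{\langle u,v\rangle}=t_ut_v$ and $t_wP_w=J_w[1-N]$. For each module $M$ there is a triangle
$$L_wM\to t_wM\to Y$$
with $Y$ in the extension closure of $\operatorname{add}J_w[1-N]$ and $\operatorname{add}J_w[2-N]$.

*Proof.* By (2.2), $t_EF=L_EF$ whenever $\operatorname{Hom}^*_{D_\infty}(F,E)=0$. Together with $t_{t_EF}t_E=t_Et_F$, this gives invariance under mutation. It also shows that $t_w=L_w$ on objects of $D^b({}^\perp w)$.

For exceptional $E\in w$, use a sequence ending in $E$ to obtain $t_wE=\nu_wE[1-N]$. Finally, $M$ is an extension of a complex of projectives of $w$ in degrees $-1,0$ by an object of $D^b({}^\perp w)$. Apply $t_w$ to this triangle. ∎

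**Artin groups.** Call $T\subset I$ *spherical* if its full subquiver has only Dynkin components. For every $T$, the subgroup $A_T=\langle t_s:s\in T\rangle$ is the Artin group of that subquiver [vdL]. For spherical $T$ we use three facts from [BS, De]:

* Any two elements of $A_T$ have common upper and lower bounds in the prefix order.
* A positive element right-divisible by $t_r$ and $t_s$ is right-divisible by their least common multiple, $t_rt_s$ or $t_rt_st_r$.
* The poset of cosets of proper standard parabolic subgroups of $A_T$ is homotopy equivalent to a wedge of $(|T|-1)$-spheres.

## 3. The Deligne complex and faithfulness

Let $\mathrm{Del}$ be the poset of cosets $gA_T$ with $T$ spherical, ordered by inclusion. It is connected.

Form $\widehat Q$ by adding a vertex $o$ with one arrow to every vertex of $Q$. In this section we work in the 2-Calabi–Yau category generated by the vertex simples of $\Gamma_2\widehat Q$. Its standard heart is $H$ and its Euler form is $(\, ,)$.

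**Theorem 3.1.** The poset $\mathrm{Del}$ is contractible. If $g\in A$ and $gS_o\cong S_o$, then $g=1$.

Fix $l\ge0$. Let $M_g\in gH$ be the $l$-th cohomology of $S_o$ with respect to $gH$, and let $x_i(g)$ be the multiplicity of $gS_i$ in $M_g$. Then $x_o=\delta_{l0}$, and $x_i(gt_s)=x_i(g)$ for $i\ne s$. So $x_i(C)$ is defined for $C=gA_T$ and $i\notin T$.

Put $\mathsf U_l=\{g:S_o\in gD^{\le l}\}$, and let $\mathrm{Del}_l$ consist of the cosets in $\mathrm{Del}$ that meet $\mathsf U_l$. The heart $t_sH$ is the tilt of $H$ at the torsion class $\operatorname{add}S_s$. Hence for $g\in\mathsf U_l$:

* $gt_s\in\mathsf U_l$, and $M_{gt_s}$ is the quotient of $M_g$ by its largest subobject in $\operatorname{add}gS_s$;
* $gt_s^{-1}\in\mathsf U_l$ if and only if $\operatorname{Hom}(S_o,gS_s[-l])=\operatorname{Hom}(M_g,gS_s)$ vanishes.

For $C=gA_T\in\mathrm{Del}_l$, let $h(C)$ be the vector that equals $x(C)$ outside $T$ and satisfies $(h(C),\alpha_s)=0$ for $s\in T$. Let $\mathrm{Neg}(C)$ be the poset of cosets $C'\subset C$ in $\mathrm{Del}_l$ for which some $x_i(C')$ is defined and smaller than $h_i(C)$. Call $C$ *flat* if $\mathrm{Neg}(C)$ is empty.

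**Lemma 3.2.** Let $C\in\mathrm{Del}_l$.

(a) $\mathrm{Neg}(C)$ is empty or contractible.

(b) If $C'\subset C$ lies in $\mathrm{Del}_l$ and $h(C')=h(C)$, then $C'$ is flat if and only if $C$ is.

### 3.1 A filtration

Fix a coset $g_0A_\Sigma$ meeting $\mathsf U_l$, where $\Sigma=I$ or $\Sigma$ is spherical. Let $X$ be the poset of members of $\mathrm{Del}_l$ contained in it. For $C=gA_T\in X$, let $z=z(C)$ be the coordinatewise largest vector satisfying
$$z_i=x_i(C)\ \ (i\notin\Sigma),\qquad z_i\le x_i(C)\ \ (i\in\Sigma\setminus T),\qquad (z,\alpha_j)\le0\ \ (j\in\Sigma).$$
This vector exists. There is a solution vanishing on $\Sigma$, solutions are closed under coordinatewise maxima, and they are bounded above by $h(C)$ because inverse Dynkin Cartan matrices are nonnegative. If $C'\subset C$, then $0\le z(C')\le z(C)$.

Put $\bar T=T\cup\{i\notin T:z_i<x_i(C)\}$. Maximality gives $(z,\alpha_j)=0$ for $j\in\bar T$. The set $\bar T$ is spherical. Otherwise it supports a nonzero $y\ge0$ with all $(y,\alpha_j)\le0$, and a small multiple of $y$ could be added to $z$.

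Thus $\bar C=gA_{\bar T}$ lies in $X$, and $z(C)=z(\bar C)=h(\bar C)$. Call $C$ *tight* if $C=\bar C$. Define the *height* of $C$ to be $\sum_{j\in\Sigma}z_j(C)$. Heights are nonnegative rationals with bounded denominators.

**Lemma 3.3.** Suppose Lemma 3.2 holds for the tight cosets of height $\eta$. Then $X_{\le\eta}$ deformation retracts onto the disjoint union of $X_{<\eta}$ and the poset of flat tight cosets of height $\eta$.

*Proof.* Send $C$ to $\bar C$ in height $\eta$, and fix $X_{<\eta}$. This is an order-preserving retraction that dominates the identity. So we may discard the non-tight cosets of height $\eta$.

For tight $C$ of height $\eta$, the elements of $X_{<\eta}$ below $C$ form exactly $\mathrm{Neg}(C)$. By (b), the flat tight cosets therefore form a union of components. By (a) and Quillen's fibre lemma, the remainder retracts onto $X_{<\eta}$. ∎

### 3.2 Convex functions

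Fix $C=gA_T\in\mathrm{Del}_l$, and put $h=h(C)$ and $\mathsf U=C\cap\mathsf U_l$. The real span $E$ of the classes $gS_s$, $s\in T$, is Euclidean and independent of $g\in C$. For $e\in\mathsf U$, define a convex function on $E$ by
$$\psi_e(v)=\max_{M'}\,(v,M').$$
Here $M'$ runs over the quotients of $M_e$ in $eH$ whose kernels have composition factors among the $eS_s$, $s\in T$. Call these quotients *allowed*.

Lift each element $u$ of the Coxeter group $W_T$ to $A_T$ by a reduced word. The Weyl chambers of $E$ are the cones $\{v:(v,euS_s)\ge0\text{ for all }s\in T\}$. For $v$ in this cone put
$$c_e(v)=euA_{T'},\qquad T'=\{s\in T:(v,euS_s)=0\}.$$
This depends only on the open face containing $v$, and incident faces give comparable cosets.

**(i)** *If $(v,eS_s)\le0$, then $\psi_e(v)=\psi_{et_s}(v)$ and $c_e(v)=c_{et_s}(v)$.*

Put $S=eS_s$. In computing $\psi_e(v)$ we may assume $\operatorname{Hom}(S,M')=0$. Then $M'$ is also an allowed quotient of $M_{et_s}$ in the tilted heart. Conversely, an allowed quotient $M_{et_s}\to F$ in the tilted heart has cokernel in $\operatorname{add}S$ when viewed in $eH$. Its image $M'$ is allowed, and $(v,M')\ge(v,F)$. For the second equality, choose $u$ with a reduced word beginning with $s$.

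**(ii)** *On the chamber of $eu$,*
$$\psi_e(v)=\sum_{s\in T}(v,euS_s)\,\bigl(x_s(eu)-h_s\bigr).$$

Iterating (i) gives $\psi_e(v)=\psi_{eu}(v)=(v,M_{eu})$. The class $\sum_ih_i[euS_i]$ is orthogonal to $E$, so we may subtract it.

**(iii)** *Suppose $et_s^{-1}\in\mathsf U$, and put $S=eS_s$. If $(v,S)<0$, then moving $v$ in the direction $[S]$ until $(v,S)=0$ does not increase $\psi_e$.*

In this half-space, a maximizing $M'$ has no subobject $S$. It has no quotient $S$ either, since $\operatorname{Hom}(M_e,S)=0$. Hence $(S,M')\le0$.

**(iv)** *Any two elements of $\mathsf U$ can be reduced to a common element by steps $e\mapsto et_s^{-1}$ inside $\mathsf U$.*

Choose a common lower bound $a\in C$, and allow only steps that stay above $a$. Such sequences of steps terminate.

They are also locally confluent. This is clear for commuting generators. For adjacent $r,s$, the object $t_s^{-1}S_r$ is an extension of $S_r$ and $S_s$, and $t_s^{-1}t_r^{-1}S_s=S_r$. So if $et_r^{-1},et_s^{-1}\in\mathsf U$, the Hom criterion above gives $e(t_st_rt_s)^{-1}\in\mathsf U$. This element is still above $a$.

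The two given elements are reductions of a common upper bound, so Newman's diamond lemma proves (iv).

### 3.3 Proofs

*Proof of Lemma 3.2.* We induct on $|T|$. The case $T=\emptyset$ is trivial.

By (ii) and convexity, $c_e$ maps $\{\psi_e<0\}$ into one component of $\mathrm{Neg}(C)$. If this set is nonempty and $e'=et_s^{-1}\in\mathsf U$, then (i) and (iii) show that $\{\psi_{e'}<0\}$ is nonempty and gives the same component. Every element of $\mathrm{Neg}(C)$ is contained in some $c_e(\omega)$, where $\omega$ is a fundamental weight with $\psi_e(\omega)<0$. By (iv), $\mathrm{Neg}(C)$ is therefore connected or empty.

(b) Flatness of $C$ clearly implies flatness of $C'$. For the converse, assume $C'\ne C$. Call $v\ne0$ *flat for $e$* if $c_e(v)$ is flat and $h(c_e(v))=h$. By hypothesis, some $e\in\mathsf U$ has a flat vector $v$.

Then $\psi_e(v)=0$ is a local minimum, so $\psi_e\ge0$ everywhere. By (ii), every nonzero zero $v'$ of $\psi_e$ satisfies $h(c_e(v'))=h$. By induction, flatness propagates along paths in $\psi_e^{-1}(0)\setminus\{0\}$.

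We claim that if $e'=et_s^{-1}\in\mathsf U$, then $e'$ also has a flat vector. Put $S=eS_s$. By (i), it suffices to find a vector flat for $e$ in the half-space $(v,S)\ge0$. Statement (iii) provides one unless $v$ is a negative multiple of $[S]$.

In that remaining case, $(M',S)\ge0$ for every allowed $M'$. Suppose some $M'$ contained $S$, and let $M''$ be its quotient by its largest subobject in $\operatorname{add}S$. Then
$$0\le(M'',S)=-\dim\operatorname{Ext}^1(M'',S).$$
So $S$ would split off $M'$, contradicting $\operatorname{Hom}(M_e,S)=0$. Thus no allowed kernel has $S$ as a composition factor.

For the fundamental weight $\omega$ dual to $S$, we get $\psi_e(-\omega)=-\psi_e(\omega)$, and hence $\psi_e(\omega)=0$. If $s$ has a neighbour in $T$, the segment $[v,\omega]$ avoids $0$, so $\omega$ is flat. Otherwise $t_s$ commutes with $A_{T\setminus s}$. Right multiplication by $t_s$ then maps $c_e(\omega)\cap\mathsf U$ into $c_e(v)\cap\mathsf U$ and preserves $x_r$ for $r\ne s$. Again $\omega$ is flat. This proves the claim.

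So downward steps preserve both the existence of a flat vector and the existence of a negative value. These properties are incompatible, and (iv) gives $\mathrm{Neg}(C)=\emptyset$.

(a) Use the filtration inside $C$, with $\Sigma=T$. Then $\mathrm{Neg}(C)$ is the part of height smaller than that of $C$. By induction and Lemma 3.3, it is homotopy equivalent to a disjoint union of posets of flat tight cosets of fixed height.

Each component of such a poset has a largest element. Indeed, if $g'A_{T'}$ belongs to it and has vector $z$, put $R=\{s\in T:(z,\alpha_s)=0\}\ne T$. Then $g'A_R$ is tight with the same vector, is flat by (b), and is the same for all members of the component. So all components of $\mathrm{Neg}(C)$ are contractible, and we have seen that there is at most one. ∎

*Proof of Theorem 3.1.* Take $\Sigma=I$. By Lemma 3.3, the inclusion of the height-zero part in $\mathrm{Del}_l$ is a homotopy equivalence onto a union of components.

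For $l>0$, the height-zero part retracts onto the cosets $eA_T$, $e\in\mathsf U_l$, with $x=0$ outside $T$. These form $\mathrm{Del}_{l-1}$. Indeed, for such a coset $\psi_e$ vanishes on the antidominant chamber, so (ii) gives $M_{eu}=0$ for the longest element $u\in W_T$.

For $l=0$, the height-zero part is the discrete set
$$G_0=\{g\in\mathsf U_0:x_i(g)=0\text{ for all }i\in I\},$$
because $(\alpha_o,\alpha_i)<0$ for all $i\in I$.

Therefore $G_0\to\mathrm{Del}=\bigcup_l\mathrm{Del}_l$ is a homotopy equivalence onto a union of components. Since $\mathrm{Del}$ is connected and $G_0$ contains the stabilizer of $S_o$, both assertions follow. ∎

**Corollary 3.4.** For $3\le N<\infty$, only the identity of $A$ preserves the heart $\mathcal A\subset D_N$.

*Proof.* Such a $g$ permutes the $S_i$. Work in $D_N(\widehat Q)$ and put $Y=gS_o$. Then
$$\operatorname{Hom}^{\le0}(S_i,Y)=0=\operatorname{Hom}^{\le0}(Y,S_i)\qquad(i\in I).$$
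So the socle of the lowest cohomology of $Y$ and the top of its highest cohomology involve only $S_o$. But $S_o$ occurs exactly once in $H^*(Y)$, in degree $0$. Hence $Y=S_o$.

The algebras $\Gamma_N\widehat Q$, $N\ge2$, are regradings of one bigraded dg algebra [IQ]. The twists lift to bigraded modules and commute with totalization, which preserves the total dimension of cohomology. Thus $\dim H^*(gS_o)=1$ also for $N=2$, and Theorem 3.1 applies. ∎

## 4. The interval complex

The interval complex $K$ is the $\Delta$-complex with one $j$-cell for each chain $0<w_1<\dots<w_j$ in $NC$. Its faces are obtained by omitting a term, or by passing to the chain $(w_i\cap{}^\perp w_1)_{i\ge2}$. The *label* of the cell is $w_j$, and the unique vertex has label $0$. Cells with label contained in $w$ form the interval complex $K(w)$ of $w$.

Call $v\subset w$ *sincere in $w$* if it lies in no proper Serre subcategory of $w$. Let $K^{ns}(w)\subset K(w)$ consist of the cells whose labels are not sincere in $w$, and put $K^{ns}=K^{ns}(c)$.

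The group $\pi_1K$ is the dual Artin group. It has generators $[w]$ and relations $[\langle u,v\rangle]=[u][v]$. The homomorphism $A\to\pi_1K$, $t_i\mapsto[S_i]$, is onto by transitivity of mutations. It is injective by Corollary 3.4, since Lemma 2.1 factors the twist action through it. We identify $\pi_1K=A$ and $[w]=t_w$.

The universal cover $\widetilde K$ is thus the simplicial complex on $A$ with simplices $\{g,gt_{w_1},\dots,gt_{w_j}\}$. Theorem C is the following statement.

**Theorem 4.1.** $\widetilde K$ is contractible.

**Lemma 4.2.** Let $u\subset w$ lie in $NC$, with $u$ sincere in $\mathcal A$. Then $u$ is sincere in $w$ if and only if $w^\perp$ is a Serre subcategory of $u^\perp$.

*Proof.* Suppose $u$ is sincere in $w$, and let $M'\in u^\perp$ be a submodule of $M\in w^\perp$. Then $\operatorname{Hom}(w,M')=0$, so $\operatorname{Ext}^1(-,M')$ is exact on $w$. It vanishes on $u$, and hence on $w$. Thus $M'$ and $M/M'$ lie in $w^\perp$.

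Conversely, suppose $w^\perp$ is Serre in $u^\perp$, but $u$ lies in a Serre subcategory $v\subset w$ of corank one. Write $w=\langle v,P\rangle$ with $P$ projective in $w$. Then $J=\nu_wP=L_vP$ is a module, and $v^\perp=\langle w^\perp,J\rangle$.

Since $w^\perp$ is Serre in $v^\perp$, the module $J$ is projective in $v^\perp$. Hence
$$\nu_cP=L_{w^\perp}L_vP=\nu_{v^\perp}J$$
is a module, so $P$ is projective in $\mathcal A$. As $\operatorname{Hom}(P,u)=0$, this contradicts sincerity. ∎

*Proof of Theorem 4.1.* Induct on $n$. The cases $n\le1$ are clear. For $n\ge2$ it suffices to prove that $\widetilde K$ is acyclic.

**Step 1: the non-sincere part.** The preimage $\widetilde K^{ns}$ is covered by subcomplexes indexed by the cosets $gA_T$ with $T\ne I$. These are contractible by induction, and each cell lies in a smallest one. So $\widetilde K^{ns}$ is homotopy equivalent to the poset of these cosets.

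If $I$ is spherical, this poset is $(n-2)$-connected by Deligne's theorem. Otherwise it is equivalent to $\mathrm{Del}$ by Quillen's lemma and Theorem 3.1 for the subquivers, and hence is contractible.

The same argument applies to every $u<c$. Together with induction, it gives
$$H_j(K(u),K^{ns}(u))=0\quad\text{for }j<\operatorname{rk}u,\tag{4.1}$$
with arbitrary local coefficients.

**Step 2: proper labels.** Let $\widetilde K_{<c}$ consist of the cells whose label is not $c$. We claim that
$$H_j(\widetilde K_{<c},\widetilde K^{ns})=0\quad\text{for }j\le n-2.$$

Replace $\widetilde K_{<c}$ by the complex of product cells $(w_0<\dots<w_a)\times s$, where $w_a<c$ and the label $v$ of $s$ is contained in $w_0$. The fibre over $s$ is the contractible poset $[v,c)$. So this replacement does not change homology, also relative to the cells with non-sincere $v$.

Assign to a product cell the Serre closure $u$ of $v$ in $w_0$. Define
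$$\operatorname{ht}(u)=\sum_{E\text{ simple in }u}(n+1)^{\dim_kE}.$$
Passing to a proper Serre subcategory lowers $\operatorname{ht}$. So does replacing $u$ by its Serre closure in a larger $w$, unless $u$ is unchanged. Indeed, the simples of $u$ that are not simple in $w$ get replaced by at most $n$ proper composition factors. Hence on any face, $u$ is either unchanged or has smaller height.

Filter by height. Modulo the non-sincere part, the graded pieces are indexed by sincere $u<c$. The piece for $u$ is
$$C_*([u,c),\Pi_u)\otimes C_*(K(u),K^{ns}(u);\mathbb ZA),$$
where $\Pi_u$ consists of the $w\in[u,c)$ in which $u$ is not a Serre subcategory.

Put $r=\operatorname{rk}u$. Taking the Serre closure of $u$ in $w$ retracts $\Pi_u$ onto
$$\{w:u<w<c,\ u\text{ sincere in }w\}.$$
By Lemma 4.2, this is the proper part of a Boolean lattice of rank $n-r$. So the first tensor factor has homology only in degree $n-r-1$. The claim now follows from (4.1).

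**Step 3: the label $c$.** Let $\overline{NC}=NC\setminus\{0,c\}$. Repeat Step 2 for its order complex, labelling a chain by its largest element.

For $u$ of rank $r$, the poset $(0,u]$ is contractible, and its non-sincere part retracts onto the proper nonzero Serre subcategories, which form an $(r-2)$-sphere. So the graded pieces now have homology only in degree $(n-r-1)+(r-1)=n-2$. The non-sincere part of $\overline{NC}$ is likewise an $(n-2)$-sphere up to homotopy. Hence $\widetilde H_j(\overline{NC})=0$ for $j<n-2$.

It follows that
$$H_j(\widetilde K,\widetilde K_{<c})=\mathbb ZA\otimes\widetilde H_{j-2}(\overline{NC})=0\quad\text{for }j<n.$$
Steps 1–3 give $\widetilde H_j(\widetilde K)=0$ for $j\le n-2$.

**Step 4: the top degrees.** Let $\mathcal B$ be the simplicial image of $\widetilde K$ under $g\mapsto g\langle t_c\rangle$. The vertices above a simplex of $\mathcal B$ form a bi-infinite sequence, ordered by exponent sum. The simplices they span are exactly the subsets of the windows from $g$ to $gt_c$. This preimage is contractible, so $\widetilde K\simeq\mathcal B$.

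The complex $\mathcal B$ has dimension $n-1$, and its vertex links are copies of $\overline{NC}$. It remains to show that it has no nonzero $(n-1)$-cycle.

Put $F=\mathbb R((q))$ and $O=\mathbb R[[q]]$, and let $\Lambda_w\subset\Lambda$ be the span of $w$. The Euler form is nondegenerate on $\Lambda_w$. We can therefore define an operator $t_w$ on $\Lambda\otimes F$ by
$$t_wy-y\in\Lambda_w\otimes F,\qquad\langle x,t_wy\rangle=-q\langle y,x\rangle\quad(x\in\Lambda_w).$$
If $w=\langle u,v\rangle$, then $\langle\Lambda_v,\Lambda_u\rangle=0$ shows that $t_ut_v$ satisfies the conditions defining $t_w$. Also $t_c$ is $q$ times an invertible real matrix. This gives a representation of $A$, the Burau representation.

For $L=\Lambda\otimes O$ we have
$$qL=t_cL\subset t_wL\subset L,\qquad t_wL/qL=\Lambda_{w^\perp}.$$
So $g\mapsto[gL]$ maps $\mathcal B$ to the building of homothety classes of lattices. It is injective on each link. Indeed, $\Lambda_{w^\perp}$ determines $\Lambda_w$, hence the operator $t_w$ at $q=1$, which is the element of $[1,c]$ corresponding to $w$.

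Choose a nonzero vector $x$ and a nonzero covector $\xi$ with $\xi(x)=0$. For a lattice $L'$, let $a,b$ be minimal with $q^ax\in L'$ and $q^b\xi(L')\subset O$. Then $f(L')=a+b$ depends only on $[L']$.

Let $\bar x$ and $\bar\xi$ be the resulting nonzero vector and covector on $L'/qL'$. Passing to the neighbour given by a subspace $U$ raises $a$ by one exactly when $\bar x\notin U$. It lowers $b$ by one exactly when $U\subset\ker\bar\xi$. So the neighbours at which $f$ does not increase form the poset
$$\{U\text{ proper and nonzero}:\ \bar x\in U\ \text{ or }\ U\subset\ker\bar\xi\}.$$
This poset is contractible, via $U\supset U\cap\ker\bar\xi\subset\ker\bar\xi$. Having dimension at most $n-2$, it carries no nonzero reduced $(n-2)$-cycle.

But a nonzero $(n-1)$-cycle of $\mathcal B$ would produce one, by taking its link at a vertex of its support where $f$ is largest. ∎

## 5. Charts on stability spaces

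Let $3\le N\le\infty$. Write $\sigma=(Z,\mathcal P)$ and $\theta=\operatorname{Im}Z$. For a length heart $H$ of $D_N$, define the open set
$$U_H=\{\sigma:H\subset\mathcal P(-1,1)\}.$$
A *phase condition* is a condition $G\in\mathcal P(>0)$ or $G\in\mathcal P(<0)$ on a fixed object $G$. Each $U_H$ is defined by finitely many phase conditions.

For $\sigma\in U_H$, the t-structures with aisles $\mathcal P(>0)$ and $\mathcal P(\ge0)$ are tilts of $H$ at the torsion pairs determined by $\theta$. Explicitly:

* $G\in\mathcal P(>0)$ if and only if $G\in D_H^{\le0}$ and $\theta>0$ on all nonzero quotients of $H^0_H(G)$;
* $G\in\mathcal P(<0)$ if and only if $G\in D_H^{\ge0}$ and $\theta<0$ on all nonzero subobjects of $H^0_H(G)$.

Thus on $U_H$ a phase condition is either impossible or a finite system of strict linear inequalities in $\theta$.

**Lemma 5.1.** A subset $U\subset U_H$ defined by finitely many phase conditions is contractible if the corresponding system is solvable, and empty otherwise.

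*Proof.* Let $U^+\subset U$ be the locus where $\mathcal P(-\frac12,\frac12]=H$ and $\operatorname{Re}Z>0$ on the simples of $H$. It is the product of the convex solution set with $\mathbb R_{>0}^n$.

Let $\ell$ be the length function of $H$, and deform $\sigma\in U$ along $Z_\lambda=Z+\lambda\ell$, $\lambda\ge0$. A deformation with constant imaginary part preserves the heart $\mathcal P(0,1]$ [Ba]. It then also preserves $\mathcal P(1)$, so it stays in $U$. We show that it exists for all $\lambda$.

For some $\varepsilon>0$ we have $H\subset\mathcal P[-1+\varepsilon,1-\varepsilon]$. By the support property there are $a,b>0$ such that
$$a\|X\|\le\operatorname{Re}Z(X)+b|\theta(X)|\tag{5.1}$$
for $X$ in $H\cap\mathcal P(>0)$ or in $H\cap\mathcal P(\le0)$. The same inequality holds for $Z_\lambda$.

Let $E\in\mathcal P(0,1]$ be $Z_\lambda$-semistable. Write $0\to F[1]\to E\to T\to0$ with $T$ and $F$ in these two classes. If one of them is zero, (5.1) bounds $\|E\|$ by a constant times $|Z_\lambda(E)|$. Otherwise semistability gives $\theta(F)<0$ and
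$$\frac{\operatorname{Re}Z_\lambda(T)}{\theta(T)}+\frac{\operatorname{Re}Z_\lambda(F)}{|\theta(F)|}\le0.$$
Both terms are at least $-b$, so both are at most $b$. Then (5.1) gives $a\|E\|\le2b\,\theta(E)$.

The support constant is therefore independent of $\lambda$, and the deformation theorem [Br, Ba] extends the path indefinitely. For large $\lambda$ the path lies in $U^+$, since a stability condition is determined by its heart and charge. This flow preserves $U^+$ and moves each compact subset of $U$ into it. So $U^+\to U$ is a homotopy equivalence. ∎

For an aisle $\mathcal U$, the symbol $\mathcal U^\perp$ denotes the right orthogonal with respect to degree-zero morphisms.

**Lemma 5.2.** Let $\mathcal U\subset D^{\le0}$ be the aisle of a bounded t-structure on $D_\infty$, and put $\mathcal U_1=\mathcal U\cap D^{\le-1}$. There is $w\in NC$ such that:

(a) $J_w\in\mathcal U\cap\mathcal A\subset w$ and $w[1]\subset\mathcal U$;

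(b) $p_w\mathcal U\subset\mathcal U$, $L_w\mathcal U\subset\mathcal U$ and $L_w(\mathcal U_1^\perp)\subset\mathcal U^\perp$;

(c) this t-structure, and its tilt at any torsion pair, restrict to $D^b(w)$ and $D^b(w^\perp)$.

*Proof.* Recall that every object of $D_\infty$ is a sum of shifted modules, and that aisles are closed under summands.

(a) Take the truncation triangle $J\to J_c\to Y$. Since $\operatorname{Hom}(-,J)=\operatorname{Hom}(-,J_c)$ on $\mathcal U$, the object $J$ is a module.

For $M\in\mathcal U\cap\mathcal A$ we have $\operatorname{Hom}^*(M,Y)=0$. In nonpositive degrees this is orthogonality. In positive degrees it follows from heredity and injectivity of $J_c$. Hence $\operatorname{Ext}^1(M,J)=0$. So $J$ is rigid and generates some $w\in NC$. Moreover $J=p_wJ_c$, which is an injective cogenerator of $w$.

Each such $M$ embeds in a power of $J$, with cokernel $M'\in\mathcal U$. Likewise $M'$ embeds in a power of $J$, with cokernel $M''\in\mathcal U$. By heredity, $\operatorname{Ext}^1(M'',M')=0$. Thus $M'\in\operatorname{add}J$ and $M\in w$. Injective resolutions in $w$ give $w[1]\subset\mathcal U$.

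(b) An indecomposable object of $\mathcal U$ lies in $w$ or has the form $M[j]$ with $j\ge1$. Since $p_wM$ is a complex of injectives of $w$ in degrees $0,1$, the first two inclusions follow.

Suppose $M[1]\in\mathcal U$, and let $g:M\to W$ be a module map with $W\in w$. Embed $W$ in some $J^a$. The cone of $M\to J^a$ lies in $\mathcal U$, and its two summands show that
$$(\ker g)[1]\in\mathcal U_1,\qquad\operatorname{im}g\in w.\tag{5.2}$$

Now let $Y\in\mathcal U_1^\perp$. By (a), $p_wY\in D^{\ge0}$. Let $f:X\to L_wY$ with $X\in\mathcal U$ indecomposable. If $X\in w$, then $f=0$. Otherwise $X\in\mathcal U_1$, and we consider the composite $X\to p_wY[1]$.

If the composite vanishes, then $f$ lifts to $Y$ and is zero. If not, then $X=M[1]$ and the composite is given by a module map $g:M\to H^0(p_wY)$. By (5.2) and the previous case, $f$ vanishes on $(\ker g)[1]$. So it factors through $(\operatorname{im}g)[1]\in w[1]$, and is zero.

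(c) By (b) and the defining triangle, $p_w$ and $L_w$ are t-exact. So the t-structure restricts to both subcategories. The restricted hearts are kernels of exact functors, hence Serre subcategories, and every torsion pair restricts to them. ∎

Put $\Omega_m=\{\sigma:\mathcal A\subset\mathcal P(0,m)\}$.

**Lemma 5.3.** Let $N<\infty$ and $\sigma\in\Omega_N$. The t-structures with aisles $\mathcal P(>0)$ and $\mathcal P(\ge0)$ pull back along $\iota$ to bounded t-structures on $D_\infty$.

*Proof.* Since $\iota$ is faithful, it suffices to lift the truncation triangle $X\to M\to Y$ of a module $M$, for any shift $\mathcal U$ of either aisle. There is $p$ with $D^{\le p-N+1}\subset\mathcal U\subset D^{\le p}$. The triangle is trivial unless $0\le p\le N-2$.

By (2.2), $\operatorname{Ext}^j_{D_N}(\mathcal A,\mathcal A)=0$ for $2\le j\le N-2$. So an object with cohomology in $N-2$ consecutive degrees is the sum of its shifted cohomologies.

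If $p\le N-3$, then $X$ has cohomology in $[p-N+3,p]$. If $p=N-2$, then $Y$ has cohomology in $[0,N-3]$. In either case that object splits, and (2.2) shows that its map to or from $M$ comes from $D_\infty$. ∎

We use the notation $\mathcal P(\cdots)$ also for preimages in $D_\infty$. Call a length heart of $D_\infty$ *$m$-good* if its objects have cohomology only in degrees $1,\dots,m$.

**Lemma 5.4.** Let $1\le m<N$ and $\sigma\in\Omega_{m+1}$. Then some $m$-good heart lies in $\mathcal P(-1,1)$.

*Proof.* We prove this in $D^b(v)$, for every $v\in NC$ such that $v\subset\mathcal P(0,m+1)$ and both t-structures restrict to $D^b(v)$. We induct on $m$. For $m=1$, take $v[-1]$.

Let $m\ge2$. Apply Lemma 5.2 inside $v$ to $\mathcal P(\ge m)$, taking perpendiculars inside $v$. We obtain $w$ with
$$w\subset\mathcal P[m-1,m+1),\qquad w^\perp\subset\mathcal P(0,m).$$
Both t-structures restrict to both parts. By induction, $D^b(w^\perp)$ has an $(m-1)$-good heart $H_1\subset\mathcal P(-1,1)$.

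We next construct a heart in $D^b(w)$. Apply the dual of Lemma 5.2 inside $w$ to the coaisle $\mathcal P(\le m-1)$. It shows that $\mathcal F=w\cap\mathcal P(m-1)$ generates some $u\in NC$. The t-structure restricts to $D^b(u)$, where it is a tilt with torsion-free class $\mathcal F$.

Since $\theta$ vanishes on $K_0(u)$, the heart of this tilt lies in a single slice of $\mathcal P$, so it has finite length. For a finite-dimensional algebra, a tilt has a length heart exactly when the torsion pair is functorially finite. In the hereditary case this means that the torsion-free class is cogenerated by a rigid module [KY, AIR]. Let $C$ be such a module for $\mathcal F\subset u$.

Let $(\mathcal T,\mathcal F')$ be the torsion pair of $w$ in which $\mathcal F'$ is cogenerated by $C$. The triangle $(C^a/F)[-1]\to F\to C^a$ shows that $\mathcal F'\subset\mathcal P[m-1,m)$. The equality $\operatorname{Hom}(\mathcal T,\mathcal F)=0$ gives $\mathcal T\subset\mathcal P(m-1,m+1)$. So $\mathcal F'[1-m]$ and $\mathcal T[-m]$ generate a length heart $H_2\subset\mathcal P(-1,1)$ of $D^b(w)$.

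Glue $H_1$ and $H_2$ along the recollement [BBD, §1.4]. This gives a length heart $H$ with aisle
$$\mathcal U_H=\{Y:p_wY\in D^{\le0}_{H_2},\ L_wY\in D^{\le0}_{H_1}\}.$$
This aisle lies in $\mathcal P(>-1)\cap D^{\le m}$. It contains $\mathcal P(\ge0)$ by Lemma 5.2(b). It also contains $M[-1]$ for every $M\in v$, because $L_wM[-1]\in D^{\le1}$ and $p_wM[-1]\in\mathcal P(\ge m-2)$. These inclusions say that $H$ is $m$-good and lies in $\mathcal P(-1,1)$. ∎

**Proposition 5.5.** Let $1\le m<N$. Let $V\subset\Omega_{m+1}$ be defined by finitely many conditions $M\in\mathcal P(>1)$ or $M\in\mathcal P(<1)$ on modules $M$. Then $V$ is empty or contractible. The same holds with $1$ replaced by $m$ in all the conditions.

*Proof.* The last sentence follows from the rest by $k$-duality, which replaces $Q$ by $Q^{\mathrm{op}}$ and reverses phases.

*The case $N=\infty$.* For $m=1$, apply Lemma 5.1 to $\Omega_2=U_{\mathcal A[-1]}$. For $m\ge2$, we show that $V\cap\Omega_m\to V$ is a homotopy equivalence; induction then finishes this case.

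By Lemma 5.4, both spaces are covered by the $U_H$ with $H$ $m$-good. By Lemma 5.1 and the nerve theorem, it suffices to show that every nonempty set
$$U=V\cap U_{H_1}\cap\dots\cap U_{H_j}$$
meets $\Omega_m$.

Choose $\sigma\in U$ with $\mathcal P(0)=0$. Put $\mathcal U=\mathcal P(>0)$ and $\mathcal U_1=\mathcal U\cap D^{\le m-1}$. Let $w$ be given by Lemma 5.2 for $\mathcal U[m]$.

The set $U\cap\Omega_m$ is defined by requiring finitely many objects of $\mathcal U_1$ to have positive phases, and finitely many objects of $\mathcal U_1^\perp$ to have negative phases. For $H=H_1$ we have $D_H^{\le-1}\subset\mathcal U_1\subset D_H^{\le0}$. In the chart $U_H$, these conditions therefore ask for a functional $\theta'$ that is positive on finitely many nonzero objects
$$Y\in(H\cap\mathcal U_1)\cup(H\cap\mathcal U_1^\perp)[1]\ \subset\ \mathcal U_1\cap\mathcal U_1^\perp[1].$$

By Lemma 5.2(b), $L_wY\in\mathcal U\cap\mathcal U^\perp[1]=\mathcal P(0,1)$. So $\theta(L_wY)>0$ unless $Y\in D^b(w)$. In that case $Y\in w[1-m]$ by Lemma 5.2(a). Hence
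$$\theta'=\theta\circ L_w+\varepsilon(-1)^{m-1}\dim_k$$
works for small $\varepsilon>0$.

*The case $N<\infty$.* If $H$ is $m$-good, then $\operatorname{Hom}^j(H,H)=0$ in $D_\infty$ for $j>m$. By (2.2), $\iota$ creates no new morphisms of degree $\le0$ between objects of $H$. So the simples of $H$ form a simple-minded collection in $D_N$, and they generate a length heart $H'$ [KY].

The functor $\iota$ is t-exact for these hearts, fully faithful on $H$, and bijective on simples. It therefore identifies subobject lattices. Consequently a phase condition on an object of $D_\infty$ gives the same inequalities in $U_H$ and in $U_{H'}$.

By Lemma 5.4, the sets $U_{H'}$ cover $V$. By Lemma 5.1, this is a good cover with the same nerve as for $N=\infty$. ∎

**Proof of Theorem A(1).** The manifold $\mathrm{Stab}(D_\infty)$ is the increasing union of the open sets $\{\sigma:\mathcal A\subset\mathcal P(-m,m)\}\cong\Omega_{2m}$. Each is nonempty, hence contractible by Proposition 5.5. So the union is weakly contractible, and therefore contractible. ∎

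## 6. The Calabi–Yau case

Let $3\le N<\infty$. For $g\in A$ put
$$F_g=\{\sigma:g\mathcal A\subset\mathcal P(0,N-1]\},\qquad V_g=\{\sigma:g\mathcal A\subset\mathcal P(0,N)\}.$$

**Lemma 6.1.** Each $\sigma\in V_g$ lies in $F_{gt_w}$ for some $w\in NC$. The sets $F_g$ are pairwise disjoint.

*Proof.* Take $g=1$, and apply Lemmas 5.3 and 5.2 to $\mathcal U=\mathcal P(>N-1)$. Then $J_w\in\mathcal P(N-1,N)$, so the third term of the triangle in Lemma 2.1 lies in $\mathcal P(0,2)$.

Every module $M$ lies in $\mathcal U_1^\perp$, so $L_wM\in\mathcal P(\le N-1)$. Also $L_wM\in D^{\le0}\subset\mathcal P(>0)$. Hence $\sigma\in F_{t_w}$.

Now suppose that $F_1$ meets $F_g$. Then
$$D^{\le0}\subset gD^{\le N-2},\qquad gD^{\le0}\subset D^{\le N-2}.$$
Put $\Gamma=\Gamma_NQ$. The twists act on $\operatorname{per}\Gamma$, and $g\Gamma\cong\Gamma$ in the quotient $\operatorname{per}\Gamma/D_N$.

Represent this isomorphism by a roof $\Gamma\leftarrow X\to g\Gamma$ whose left arrow has cone $Y\in D_N$. The map $\Gamma\to Y$ factors through $\tau^{\le0}Y$, so we may assume $Y\in D^{\le0}$. Calabi–Yau duality [Ke] gives
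$$\operatorname{Hom}(Y[-1],g\Gamma)=\operatorname{Hom}(g\Gamma,Y[N-1])^*=0.$$
Thus the isomorphism lifts to $f:\Gamma\to g\Gamma$. By symmetry, its inverse lifts to some $f'$.

The map $f'f-1$ factors through an object of $D_N$, hence through some $Y\in D^{\le0}$. It vanishes because $\operatorname{Hom}(Y,\Gamma)=\operatorname{Hom}(\Gamma,Y[N])^*=0$. Likewise $ff'=1$. So $g\Gamma\cong\Gamma$ and $g\mathcal A=\mathcal A$. Corollary 3.4 gives $g=1$. ∎

**Lemma 6.2.** $\mathrm{Stab}^\circ(D_N)$ is a connected component of $\mathcal S=\bigcup_gV_g$.

*Proof.* The set $\mathcal S=\bigcup_gF_g$ is open and meets $\mathrm{Stab}^\circ(D_N)$. We show that it is closed.

Raising all phases by less than $1$ sends $F_g$ into $V_g$. So $\mathcal S$ is stable under raising phases. By $k$-duality, which exchanges twists with inverse twists, it is also stable under lowering phases.

A point in the closure of $\mathcal S$ has slicing within distance less than $\frac12$ of a point of some $F_g$. Raising its phases by $\frac12$ puts it in $V_g$. Hence it belongs to $\mathcal S$. ∎

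**Lemma 6.3.** For every simplex $s$ of $\widetilde K$, the set $V_s=\bigcap_{g\in s}V_g$ is contractible.

*Proof.* We may assume $s=\{1,t_{w_1},\dots,t_{w_r}\}$. By Lemma 2.1 and (2.1), a point of $V_1=\Omega_N$ lies in $V_{t_w}$ if and only if
$$J_w\in\mathcal P(>N-1)\quad\text{and}\quad B_{w,S_i}\in\mathcal P(<N-1)\ \text{ for all }i\in I.$$
By Proposition 5.5, it remains to show that $V_s$ is nonempty. For this we may enlarge the chain so that $w_r=c$.

Use the chart $U_{\mathcal A[1-N]}$. We need a functional that is positive on the nonzero quotients of each $J_{w_j}$ and negative on the nonzero submodules of each $B_{w_j,S_i}$. Take
$$\vartheta=\sum_{a=1}^r\varepsilon^a\langle J_{w_a},-\rangle$$
with $\varepsilon>0$ small.

Let $X\ne0$ be a quotient of $J_{w_j}$. For $a\le j$ we have $\operatorname{Ext}^1(J_{w_a},X)=0$. So the first $j$ terms of $\vartheta(X)$ are nonnegative, and the $j$-th is positive. Thus $\vartheta(X)>0$.

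Let $X\ne0$ be a submodule of $B_{w_j,S_i}$. Then $\operatorname{Hom}(w_j,X)=0$, and $X\subset W$ for some $W\in w_j$. We claim that $\operatorname{Hom}(J_{w_a},X)=0$ for all $a$. This is clear for $a\le j$. For $a>j$, the image of a map $J_{w_a}\to X\subset W$ is injective in $w_a$. It is therefore a summand of $W$, so it lies in $w_j$ and is zero.

Thus every term of $\vartheta(X)$ is nonpositive. The last is negative, because $J_c$ generates $D_\infty$. ∎

**Proof of Theorem A(2).** For $\sigma\in\mathcal S$, consider the subcomplex $\{s:\sigma\in V_s\}$ of $\widetilde K$. We claim that it is a cone.

Translate so that $\sigma\in F_1$. By Lemma 6.1, every vertex of this subcomplex has the form $t_w^{-1}$. Suppose a simplex has first vertex $t_w^{-1}$, last vertex $t_{w'}^{-1}$ and label $v$. Then $t_w=t_vt_{w'}$. Exponent sums show that the ranks add, so $v\le w$ in the absolute order. The chain defining the simplex can therefore be extended to $w$, which adds the vertex $1$. This proves the claim.

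We now use [Lu, Theorem A.3.1]. It says that a space is the homotopy colimit of a diagram of open subsets if, for each point, the indices of the subsets containing that point form a weakly contractible category. Together with Lemma 6.3, it gives
$$\mathcal S\simeq\operatorname*{hocolim}_sV_s\simeq\widetilde K.$$
By Theorem 4.1, $\mathcal S$ is contractible. By Lemma 6.2, it equals $\mathrm{Stab}^\circ(D_N)$.

Finally, every point can be rotated into an open set $g\Omega_{N-1}\subset F_g$, whose $A$-translates are pairwise disjoint. Since $A$ acts by isometries commuting with rotation, the action is free and properly discontinuous. ∎

## 7. Cluster complexes

**Proof of Theorem B.** The vertices of the cluster complex $\Delta$ are the exceptional modules and the shifted indecomposable projectives $P_i[1]$. For a module $X$ put $(X^+,X^-)=(X,\tau X)$. For $X=P_i[1]$ put $(X^+,X^-)=(0,\nu_cP_i)$. Then for all modules $M$,
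$$\langle X,M\rangle=\dim\operatorname{Hom}(X^+,M)-\dim\operatorname{Hom}(M,X^-).$$
Objects $X,Y$ are compatible exactly when $\operatorname{Hom}(X^+,Y^-)=0=\operatorname{Hom}(Y^+,X^-)$.

For a vertex $X$, let $O_X\subset\Lambda$ consist of the $d$ such that $\langle d,-\rangle$ is positive on the nonzero quotients of $X^+$ and negative on the nonzero submodules of $X^-$. This is an open convex cone containing $[X]$. Its closure contains $[Y]$ for every $Y$ compatible with $X$. If $O_X$ meets $O_Y$, then $X$ and $Y$ are compatible, as one sees by considering the image of a morphism.

Let $W$ be the Weyl group, and put
$$\mathcal I=\{d\in\Lambda:gd\ge0\text{ for all }g\in W\}.$$
This is a closed pointed convex cone. If $Q$ is not Dynkin, it contains an imaginary root $y$. Then $\Lambda\setminus\mathcal I$ is star-shaped about $-y$, and hence contractible. We show that $\Delta$ is a homotopy retract of it.

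First, $(d,d)\le0$ on $\mathcal I$. Suppose instead that $(d,d)>0$, and let $|d|$ be the coordinate sum. Some $i$ satisfies $(d,\alpha_i)\ge(d,d)/|d|$, and the corresponding reflection lowers $|d|$ by at least this amount. Iterating contradicts positivity.

A nonzero positive combination of compatible vertices either has a negative coordinate or satisfies $(d,d)>0$. So $X\mapsto[X]$ extends linearly to a map $\Delta\to\Lambda\setminus\mathcal I$. It sends each open simplex having $X$ as a vertex into $O_X$.

Second, the $O_X$ cover $\Lambda\setminus\mathcal I$. Suppose $d$ lies in none of them, and approximate $d$ by rational vectors. By the generic decomposition [IOTW], each is a nonnegative combination of pairwise compatible bricks and shifted projectives. The coefficient of any fixed vertex $X$ tends to zero, since otherwise
$$d\in\mathbb R_{>0}[X]+\overline{O_X}\subset O_X.$$
Bricks have positive roots as their classes, and those with real roots are exceptional. A fixed $g\in W$ makes only finitely many positive roots negative, all of them real. Hence $gd\ge0$, and $d\in\mathcal I$.

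A partition of unity subordinate to the $O_X$ now gives a map $\Lambda\setminus\mathcal I\to\Delta$. The composite $\Delta\to\Delta$ moves each point within a simplex, so it is homotopic to the identity. Thus $\Delta$ is contractible.

For Dynkin $Q$, the complex $\Delta$ is an $(n-1)$-sphere [IOTW]. For any $Q$, the link of a face with $n-r$ vertices is the cluster complex of an acyclic quiver with $r$ vertices [Ja]. For $r=2$ it is a square, a pentagon or a line. For $r\ge3$ it is simply connected, by the above.

The cone over $\Delta$ is built from the exchange graph by attaching the cones over these links, for $r=2,\dots,n$. The attachments with $r\ge3$ do not change $\pi_1$. So the squares and pentagons, joined to the base point by arbitrary paths, generate $\pi_1$ of the exchange graph.

Under this hypothesis, King and Qiu [KQ, §2] show that the fundamental group of the cluster exchange groupoid is generated by the local twists at the initial cluster. They also show that these satisfy the relations of $\mathrm{Br}(Q)$ and map to the spherical twists of $D_3$. So $\mathrm{Br}(Q)$ surjects onto this fundamental group, and Corollary 3.4 shows that the surjection is injective. ∎

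## References

* [AIR] T. Adachi, O. Iyama, I. Reiten, *τ-tilting theory*, Compos. Math. 150 (2014).
* [As] S. Asai, *The wall-chamber structures of the real Grothendieck groups*, Adv. Math. 381 (2021).
* [Ba] A. Bayer, *A short proof of the deformation property of Bridgeland stability conditions*, Math. Ann. 375 (2019).
* [BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).
* [Be] D. Bessis, *The dual braid monoid*, Ann. Sci. ENS 36 (2003).
* [Br] T. Bridgeland, *Stability conditions on triangulated categories*, Ann. of Math. 166 (2007).
* [Bs] M. Bestvina, *Non-positively curved aspects of Artin groups of finite type*, Geom. Topol. 3 (1999).
* [BS] E. Brieskorn, K. Saito, *Artin-Gruppen und Coxeter-Gruppen*, Invent. Math. 17 (1972).
* [BW] T. Brady, C. Watt, *K(π,1)'s for Artin groups of finite type*, Geom. Dedicata 94 (2002).
* [CB] W. Crawley-Boevey, *Exceptional sequences of representations of quivers*, CMS Conf. Proc. 14 (1993).
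* [CHQY] D. Chen, J. Huang, Y. Qiu, F. Yu, *Non-asphericity of strata of genus-one differentials and stability spaces*, arXiv:2606.24135.
* [De] P. Deligne, *Les immeubles des groupes de tresses généralisés*, Invent. Math. 17 (1972).
* [DK] G. Dimitrov, L. Katzarkov, arXiv:1410.0904 and arXiv:1602.09117.
* [DPS] E. Delucchi, G. Paolini, M. Salvetti, *Dual structures on Coxeter and Artin groups of rank three*, Geom. Topol. 28 (2024).
* [HK] A. Hubery, H. Krause, *A categorification of non-crossing partitions*, J. Eur. Math. Soc. 18 (2016).
* [HKK] F. Haiden, L. Katzarkov, M. Kontsevich, *Flat surfaces and stability structures*, Publ. Math. IHÉS 126 (2017).
* [IOTW] K. Igusa, K. Orr, G. Todorov, J. Weyman, *Cluster complexes via semi-invariants*, Compos. Math. 145 (2009).
* [IQ] A. Ikeda, Y. Qiu, *q-Stability conditions on Calabi–Yau-𝕏 categories*, Compos. Math. 159 (2023).
* [IS] K. Igusa, R. Schiffler, *Exceptional sequences and clusters*, J. Algebra 323 (2010).
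* [Ja] G. Jasso, *Reduction of τ-tilting modules and torsion pairs*, IMRN (2015).
* [Ke] B. Keller, *Deformed Calabi–Yau completions*, J. Reine Angew. Math. 654 (2011).
* [KQ] A. King, Y. Qiu, *Cluster exchange groupoids and framed quadratic differentials*, Invent. Math. 220 (2020).
* [KY] S. Koenig, D. Yang, *Silting objects, simple-minded collections, t-structures and co-t-structures for finite-dimensional algebras*, Doc. Math. 19 (2014).
* [Li] C. Li, *A real reduction of the manifold of Bridgeland stability conditions*, arXiv:2506.21995.
* [Lu] J. Lurie, *Higher Algebra* (2017).
* [MS] J. McCammond, R. Sulway, *Artin groups of Euclidean type*, Invent. Math. 210 (2017).
* [OAI] OpenAI, *Harmonic heights and the Artin K(π,1) conjecture*, preprint (2026); cited from memory.
* [OW] T. Otani, D. Wu, *Stability conditions and algebraic hearts for acyclic quivers*, arXiv:2510.08961.
* [PS] G. Paolini, M. Salvetti, *Proof of the K(π,1) conjecture for affine Artin groups*, Invent. Math. 224 (2021).
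* [Q] Y. Qiu, *Decorated marked surfaces: spherical twists versus braid twists*, arXiv:1407.0806.
* [QT] Y. Qiu, L. Tang, *From green mutation to X-evolution: flows and foliations on cluster complexes*, arXiv:2501.15756.
* [QT2] Y. Qiu, L. Tang, *X-evolution flows/foliations for cluster algebras: partial Bongartz (co-)completions and acyclicity*, arXiv:2611.09155.
* [QW] Y. Qiu, J. Woolf, *Contractible stability spaces and faithful braid group actions*, Geom. Topol. 22 (2018).
* [ST] P. Seidel, R. Thomas, *Braid group actions on derived categories of coherent sheaves*, Duke Math. J. 108 (2001).
* [SvR] D. Stanley, A.-C. van Roosmalen, *t-Structures on hereditary categories*, Math. Z. 293 (2019).
* [vdL] H. van der Lek, *The homotopy type of complex hyperplane complements*, thesis, Nijmegen (1983).
* [Wa] C.-H. Wang, *Stability conditions and braid group actions on affine $A_n$ quivers*, arXiv:1902.05315.
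* [XL] *The dual Artin isomorphism for Artin groups of XL type*, arXiv:2606.13296.
* [YZ] J. Yan, S. Zhu, *Affine dual braid monoids: finite cores, exceptional cluster complexes, and Koszul resolutions*, arXiv:2608.17498.
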